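\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Control measures and property (V*)]{Control Measures and Pe\l czy\'nski's Property (V*) in Lipschitz-free Spaces}
\author{Claude}
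\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Lipschitz-free space $\F(M)$ has Pe\l czy\'nski's property (V*) whenever the complete metric space $M$ is a countable union of Borel sets, each of which has finite Nagata dimension, has finite Hausdorff dimension, is purely $1$-unrectifiable, or embeds into a reflexive Banach space. The same holds for $M=Y^*$ when $Y$ has property (u) and does not contain $\ell_1$. In particular, $\F(\ell_1)$ is weakly sequentially complete. Both results rest on the existence of a control measure for V*-sets. In contrast, $\F(L_1)$ contains $c_0$, and $\F(Y^*)$ contains $c_0$ exactly when $Y$ contains $\ell_1$. Finally, property (V*) is compactly determined for Lipschitz-free spaces, and is strictly stronger than weak sequential completeness in this class.
\end{abstract}

\maketitle

\section*{Introduction}

The Lipschitz-free space $\F(M)$ linearizes the Lipschitz maps defined on a metric space $M$. One would like to read its weak topology from the geometry of $M$, and Pe\l czy\'nski's property (V*) is a natural test of this. It asks that every bounded set which is not relatively weakly compact contain a complemented $\ell_1$-sequence. It implies weak sequential completeness, which in turn excludes copies of $c_0$.

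Most positive results descend from Bourgain's work on spaces of smooth functions \cite{Bo}. C\'uth, Doucha and Wojtaszczyk \cite{CDW} deduced from it that $\F(\R^n)$ is weakly sequentially complete. Kochanek and Perneck\'a \cite{KP} obtained (V*) for compact subsets of superreflexive spaces. Aliaga, Perneck\'a and Quero \cite{APQ} treated Hilbert spaces, $\ell_p$ for $1<p<\infty$, Carnot groups, and locally compact purely $1$-unrectifiable spaces. Most recently, Jung, Petitjean, Proch\'azka and Quilis \cite[Theorem~B]{JPPQ} proved that $\F(M)$ has (V*) whenever $M$ has finite Nagata dimension. Their proof approximates Lipschitz functions by functions with gradients in a superreflexive space, and integrates these gradients along geodesics.

In this paper we isolate a part of Bourgain's argument that holds in every compact metric space. It needs neither curves nor superreflexivity, and it attaches to each V*-set a single \emph{control measure} $\lambda$. From then on, only the infinitesimal behavior of Lipschitz functions at $\lambda$-almost every point matters. This gives our first main result.

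\begin{maintheorem}\label{A}
Let $M$ be a complete metric space which is a countable union of Borel sets, each satisfying at least one of the following conditions:
\begin{enumerate}[(i)]
\item it has finite Nagata dimension;
\item it has finite Hausdorff dimension;
\item it is purely $1$-unrectifiable;
\item it admits a bi-Lipschitz embedding into a reflexive Banach space.
\end{enumerate}
Then $\F(M)$ has property \emph{(V*)}.
\end{maintheorem}

No uniformity is required of the dimensions or the constants. Since completion preserves the Nagata dimension, \cite[Theorem~B]{JPPQ} is the case of a single set of type (i).

We next leave the reflexive setting. Whether $\F(\ell_1)$ is weakly sequentially complete is recorded as an open problem in \cite[Section~1.6]{JPPQ} and in \cite{BGLMPS}. C\'uth and Kalenda \cite{CK} recently showed that this space is not complemented in its bidual. The problem nevertheless has a positive answer.

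\begin{maintheorem}\label{B}
Let $Y$ be a Banach space.
\begin{enumerate}[(a)]
\item If $Y$ has Pe\l czy\'nski's property \emph{(u)} and does not contain $\ell_1$, then $\F(Y^*)$ has property \emph{(V*)}. In particular, $\F(\ell_1)$ has property \emph{(V*)}.
\item $\F(Y^*)$ contains $c_0$ if and only if $Y$ contains $\ell_1$.
\end{enumerate}
\end{maintheorem}

Part (a) covers the trace class and every space with an unconditional basis that does not contain $c_0$. Among hypotheses on $Y$ that pass to subspaces, the one in (a) is the weakest possible (Corollary~\ref{cor:hered}). One might now expect that (V*) always passes from a Banach space $X$ to $\F(X)$. This is false, even for separable duals.

\begin{maintheorem}\label{C}
\leavevmode
\begin{enumerate}[(a)]
\item For every $\ep>0$, the space $\F(L_1)$ contains a $(1+\ep)$-isomorphic copy of $c_0$.
\item There is a separable dual Banach lattice $X$ with property \emph{(V*)} such that $\F(X)$ is not weakly sequentially complete.
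\end{enumerate}
\end{maintheorem}

In particular, $\F(L_1)$ does not embed linearly into $\F(\ell_1)$. We do not have a linear description of all the Banach spaces whose free space has (V*). Our last result, together with Theorem~\ref{A}, answers Questions 1--4 of \cite{APQ}.

\begin{maintheorem}\label{D}
\leavevmode
\begin{enumerate}[(a)]
\item If $M$ is complete and $\F(K)$ has property \emph{(V*)} for every compact $K\subset M$, then $\F(M)$ has property \emph{(V*)}.
\item There are compact metric spaces $K_1,K_2$ such that $\F(K_1)$ is weakly sequentially complete but fails \emph{(V*)}, and $\F(K_2)$ does not contain $c_0$ but is not weakly sequentially complete.
\end{enumerate}
\end{maintheorem}

Section~\ref{s:compact} contains the reduction to compact spaces, and Section~\ref{s:control} the construction of control measures. These are applied to metric spaces in Section~\ref{s:metric} and to dual spaces in Section~\ref{s:dual}. The counterexamples are in Section~\ref{s:ex}.

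\section{Preliminaries}

\subsection{Notation}
Banach spaces are real, and ``contains'' refers to isomorphic copies. Metric spaces have a base point $0$, and measures are finite, positive and Borel. We put $[K]_\eta=\{x:d(x,K)\le\eta\}$. The Lipschitz constant of a map $f$ is $\Lip(f)$, and its \emph{asymptotic Lipschitz constant} is the upper semicontinuous function
\[
\Lip_af(x)=\inf_{r>0}\Lip(f|_{B(x,r)}).
\]
It is subadditive in $f$, and $\Lip_a(\varphi f)\le|\varphi|\Lip_af+|f|\Lip_a\varphi$. A tuple $(z_1,\dots,z_k)$ of real functions is always viewed as a map into $\ell_1^k$.

A \emph{convex block sequence} of $(f_k)$ is a sequence $g_k\in\operatorname{conv}\{f_i:i\in I_k\}$, where $I_1<I_2<\cdots$ are finite subsets of $\N$.

\subsection{Lipschitz-free spaces}
The space $\F(M)$ is the closed span of the evaluations $\delta(x)$ in $\Lip_0(M)^*$, and $\F(M)^*=\Lip_0(M)$. If $0\in K\subset M$, then $\F(K)$ is a subspace of $\F(M)$. Every $\mu$ with $\|\mu\|<1$ can be written as
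\begin{equation}\label{eq:mol}
\mu=\sum_ia_i\frac{\delta(x_i)-\delta(y_i)}{d(x_i,y_i)},\qquad a_i\ge0,\quad\sum_ia_i\le1.
\end{equation}
Every separable Banach space $X$ embeds linearly into $\F(X)$ \cite{GK}.

For any real Lipschitz function $f$ and any bounded $\Gamma\subset\F(M)$, we write
\[
\langle f,\mu\rangle=\langle f-f(0),\mu\rangle,\qquad p_\Gamma(f)=\sup_{\mu\in\Gamma}|\langle f,\mu\rangle|.
\]
The seminorm $p_\Gamma$ is lower semicontinuous along pointwise convergent sequences with bounded Lipschitz constants.

\subsection{Properties (V*) and (u)}
A series $\sum x_k$ in $X$ is \emph{weakly unconditionally Cauchy} (WUC) if $\sum|x^*(x_k)|<\infty$ for all $x^*\in X^*$. Equivalently, the finite sums $\sum\pm x_k$ are uniformly bounded. A series $\sum h_k$ of Lipschitz functions, taken modulo constants, is therefore WUC if and only if
\[
\sum_k|h_k(x)-h_k(y)|\le C\,d(x,y)\qquad(x,y\in M)
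\]
for some $C$. A bounded set $\Gamma\subset X$ is a \emph{V*-set} if the terms of every WUC series in $X^*$ tend to $0$ uniformly on $\Gamma$. Weakly precompact sets are V*-sets, and operators map V*-sets to V*-sets. The space $X$ has \emph{property (V*)} if all its V*-sets are relatively weakly compact.

A space $Y$ has \emph{property (u)} if for every weakly Cauchy sequence $(y_k)$ there is a WUC series $\sum u_j$ with $y_k-\sum_{j\le k}u_j\to0$ weakly. This property passes to subspaces, and it holds in reflexive spaces and in spaces with an unconditional basis \cite{LT}.

\begin{lemma}\label{lem:james}
Let $K$ be a compact metric space, and let $\mathcal D\subset B_{\Lip_0(K)}$ be dense for uniform convergence. If $\Gamma\subset\F(K)$ is bounded and not relatively weakly compact, then there are $\xi>0$ and a uniformly convergent sequence $(f_k)$ in $\mathcal D$ such that $p_\Gamma(g_{k+1}-g_k)\ge\xi$ for every convex block sequence $(g_k)$ of $(f_k)$ and every $k$.
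\end{lemma}

\begin{proof}
The space $\F(K)$ embeds isometrically into $\ell_\infty(\mathcal D)$. By Grothendieck's double limit criterion \cite{Gr}, there are $f_k\in\mathcal D$ and $\mu_n\in\Gamma$ such that $\alpha=\lim_k\lim_n\langle f_k,\mu_n\rangle$ and $\beta=\lim_n\lim_k\langle f_k,\mu_n\rangle$ exist and differ. Put $\xi=|\alpha-\beta|/3$. After passing to subsequences, $(f_k)$ converges uniformly, and $\langle f_k,\mu_n\rangle$ is within $\xi$ of $\alpha$ for $k\le n$ and within $\xi$ of $\beta$ for $k>n$. Now test $g_{k+1}-g_k$ against $\mu_{\max I_k}$.
\end{proof}

\subsection{Smooth cylindrical functions}
Let $\mathcal C(Y)$ be the space of functions on $Y^*$ of the form $g(x)=G(x|_E)$, where $E\subset Y$ is finite-dimensional and $G$ is Lipschitz and $C^1$ on $E^*$. The derivative $\nabla g\colon Y^*\to Y$ is continuous and bounded by $\Lip(g)$. On any subset of $Y^*$, the mean value inequality gives
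\begin{equation}\label{eq:grad}
\Lip_a(g_1,\dots,g_k)(x)\le\max_\pm\Big\|\sum_{j\le k}\pm\nabla g_j(x)\Big\|\qquad(g_j\in\mathcal C(Y)).
\end{equation}
The following approximation is standard.

\begin{lemma}\label{lem:smooth}
Every $1$-Lipschitz function $f$ on a compact set $K\subset Y^*$ is a uniform limit on $K$ of $1$-Lipschitz members of $\mathcal C(Y)$.
\end{lemma}

\begin{proof}
Given $\eta>0$, compactness provides a finite-dimensional $E\subset Y$ with $\|(x-x')|_E\|\ge\|x-x'\|-\eta$ for $x,x'\in K$. The function $G(u)=\min_{x'\in K}(f(x')+\|u-x'|_E\|)$ is $1$-Lipschitz on $E^*$, and $f(x)-\eta\le G(x|_E)\le f(x)$ on $K$. It remains to mollify $G$.
\end{proof}

\section{Compact determination of property (V*)}\label{s:compact}

A subset of $\F(K)$ which is a V*-set in $\F(M)$ need not be one in $\F(K)$, because WUC series need not extend. We repair this by enlarging $K$ slightly.

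\begin{proposition}\label{prop:enlarge}
Let $0\in K\subset M$ with $K$ compact. There is a compact set $K'$ with $K\subset K'\subset M$ such that $K'\setminus[K]_\eta$ is finite for all $\eta>0$, and every $\Gamma\subset\F(K)$ which is a V*-set in $\F(M)$ is a V*-set in $\F(K')$.
\end{proposition}

\begin{proof}
Consider the compact set $Q=\{a\in\ell_1:|a_n|\le2^{-n}\text{ for all }n\}$. Put $M_0=M$ and $M_j=[K]_{2^{-j}}$ for $j\ge1$.

\textbf{Step 1. Definition of $K'$.}
For each $j\ge0$ there is a finite set $S_j\subset M_j$ with the following property: for every $1$-Lipschitz $G\colon K\cup S_j\to Q$ there is a $1$-Lipschitz $G_j\colon M_j\to Q$ with $\|G-G_j\|\le2^{-j}$ on $K$. Otherwise, choose a counterexample $G^S$ for every finite $S\subset M_j$. By Tychonoff's theorem, a subnet of $(G^S)$ converges pointwise to a $1$-Lipschitz map $M_j\to Q$. The convergence is uniform on $K$, which is a contradiction. Put $K'=K\cup\bigcup_jS_j$.

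\textbf{Step 2. If $G\colon K'\to Q$ is $1$-Lipschitz, then $G|_K$ has a Lipschitz extension $H\colon M\to\ell_1$.}
Take $G_j$ as above. Put $\rho=d(\cdot,K)$ and $\chi_j=\min\{1,(2-2^{j+1}\rho)^+\}$ for $j\ge1$. We have $\|G_j-G_{j-1}\|\le5\cdot2^{-j}$ on $M_j$. Hence $D_j=\chi_j(G_j-G_{j-1})$, extended by $0$, is $12$-Lipschitz on $M$. The map
\[
H=G_0+\sum_{j\ge1}D_j
\]
equals $G$ on $K$. For $x\notin K$, the vector $H(x)$ is a convex combination of vectors $G_i(x)$ with $2^{-i}\le4\rho(x)$. Thus $\|H(x)-G(\bar x)\|\le5\rho(x)$, where $\bar x\in K$ is a point nearest to $x$.

Let $\rho(y)\le\rho(x)$. If $\rho(x)\le2d(x,y)$, then
\[
\|H(x)-H(y)\|\le12\rho(x)+d(x,y)\le25d(x,y).
\]
Otherwise $\rho(y)>\rho(x)/2$. There is then $i\ge0$ such that $x,y\in M_i$ and $H=G_i+D_{i+1}+D_{i+2}$ at both points, and the same bound follows.

\textbf{Step 3. Conclusion.}
Suppose that $\sum g_n$ is WUC in $\Lip_0(K')$ and $\inf_np_\Gamma(g_n)>0$. After scaling, $G=(g_n)\colon K'\to\ell_1$ is $1$-Lipschitz. Its range is compact, so $\|g_n\|_\infty\to0$. After passing to a subsequence, $G$ takes values in $Q$. The coordinates of $H$ then form a WUC series in $\Lip_0(M)$ and agree with the $g_n$ on $K$. Hence $\Gamma$ is not a V*-set in $\F(M)$.
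\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}(a)]
Let $\Gamma\subset\F(M)$ be a V*-set and let $\ep>0$. We use the tightness of V*-sets \cite[Section~2.1]{APQ}, in the form given by \cite[Theorem~3.2]{ANPP}. It provides a compact $K\subset M$ and operators $T_n$ on $\F(M)$ that converge uniformly on $\Gamma$ to a map $T\colon\Gamma\to\F(K)$ with $\|T\mu-\mu\|\le\ep$ for all $\mu\in\Gamma$.

Each $T_n(\Gamma)$ is a V*-set in $\F(M)$, hence so is $T(\Gamma)$. By Proposition~\ref{prop:enlarge}, $T(\Gamma)$ is a V*-set in $\F(K')$, so it is relatively weakly compact. As $\ep$ is arbitrary, Grothendieck's lemma shows that $\Gamma$ is relatively weakly compact.
\end{proof}

\section{Control measures for V*-sets}\label{s:control}

In this section $K$ is an arbitrary compact metric space. For a measure $\lambda$ on $K$, put
\[
N_\lambda(f)=\|f\|_\infty+\int_K\Lip_af\,d\lambda.
\]
Our goal is the following result.

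\begin{theorem}\label{thm:control}
For every V*-set $\Gamma\subset\F(K)$ there is a measure $\lambda$ on $K$ with the following property. For each $\ep>0$ there is $C_\ep$ such that
\begin{equation}\label{eq:control}
p_\Gamma(f)\le\ep\Lip(f)+C_\ep N_\lambda(f)\qquad\text{for all Lipschitz }f\colon K\to\R.
\end{equation}
\end{theorem}

We call $\lambda$ a \emph{control measure} for $\Gamma$, by analogy with the Bartle--Dunford--Schwartz theorem. The idea of producing WUC series by cutting off uniformly small functions is Bourgain's \cite{Bo}, and it is also used in \cite{KP,APQ,JPPQ}. We need a version that does not involve curves.

\begin{lemma}\label{lem:glue}
Let $z_k$ be $1$-Lipschitz functions, let $\varphi_k\colon K\to[0,1]$ be Lipschitz, and let $L,t_k>0$. Assume that, for every $k\ge1$,
\begin{enumerate}[(a)]
\item $\sum_{j<k}|z_j(x)-z_j(y)|\le L\,d(x,y)$ whenever $\varphi_k(x)>0$ and $d(x,y)\le t_k$;
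\item $(t_k^{-1}+\Lip(\varphi_k))\|z_k\|_\infty\le2^{-k}$.
\end{enumerate}
Then $\sum\varphi_kz_k$ is WUC.
\end{lemma}

\begin{proof}
For Lipschitz functions $\varphi,z$ we have
\begin{equation}\label{eq:leibniz}
|(\varphi z)(x)-(\varphi z)(y)|\le|\varphi(x)|\,|z(x)-z(y)|+\Lip(\varphi)\|z\|_\infty d(x,y).
\end{equation}
Fix $x,y$ and $n$. Let $m\le n$ be the largest index with $\varphi_m(x)>0$ and $d(x,y)\le t_m$, and let $m=0$ if there is none. By (a), $\sum_{k\le m}|z_k(x)-z_k(y)|\le(L+1)d(x,y)$. For $m<k\le n$ we have $\varphi_k(x)|z_k(x)-z_k(y)|\le2t_k^{-1}\|z_k\|_\infty d(x,y)$. By \eqref{eq:leibniz} and (b),
\[
\sum_{k\le n}|(\varphi_kz_k)(x)-(\varphi_kz_k)(y)|\le(L+3)d(x,y).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:glue}
If the support of $\varphi_k$ lies in the open set $\{\Lip_a(z_1,\dots,z_{k-1})<L\}$, then (a) holds for some $t_k>0$ by compactness. Both $\varphi_k$ and $t_k$ can therefore be chosen before $z_k$.
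\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:control}]
We may assume that $\Gamma$ lies in the open unit ball. For each $\mu\in\Gamma$ fix a representation \eqref{eq:mol}, and let $\nu_\mu$ be the measure $\sum_ia_i\delta_{x_i}$. By \eqref{eq:leibniz},
\begin{equation}\label{eq:nu}
|\langle\psi z,\mu\rangle|\le\Lip(z)\int|\psi|\,d\nu_\mu+\Lip(\psi)\|z\|_\infty.
\end{equation}
Fix $\ep\in(0,1)$. Call $A\subset\Gamma$ \emph{small} if there are a measure $\lambda$ and $\eta>0$ such that $p_A(f)\le\ep$ for every $1$-Lipschitz $f$ with $N_\lambda(f)\le\eta$. We claim that $\Gamma$ is small, and suppose that it is not.

\textbf{Step 1. Localization.}
Finite unions of small sets are small, and the measures of mass at most $1$ form a weak$^*$ compact set. Hence there is a measure $\lambda$ such that, for every weak$^*$ neighborhood $W$ of $\lambda$, the set $\Gamma_W=\{\mu\in\Gamma:\nu_\mu\in W\}$ is not small.

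\textbf{Step 2. Construction of a WUC series.}
Suppose that $z_1,\dots,z_{k-1}$ have been chosen with $N_\lambda(z_j)\le2^{-j-2}\ep$. By Markov's inequality, the complement of the open set $U=\{\Lip_a(z_1,\dots,z_{k-1})<1\}$ has $\lambda$-measure less than $\ep/4$. Choose a Lipschitz $\varphi_k\colon K\to[0,1]$, supported in $U$, such that
\[
W=\Big\{\nu:\int(1-\varphi_k)\,d\nu<\ep/4\Big\}
\]
contains $\lambda$. Take $t_k$ from Remark~\ref{rem:glue} with $L=1$. Since $\Gamma_W$ is not small, there are $\mu_k\in\Gamma_W$ and a $1$-Lipschitz $z_k$ with
\[
|\langle z_k,\mu_k\rangle|>\ep,\qquad(1+t_k^{-1}+\Lip(\varphi_k))N_\lambda(z_k)\le2^{-k-2}\ep.
\]
By \eqref{eq:nu}, $|\langle(1-\varphi_k)z_k,\mu_k\rangle|\le\ep/2$. Thus $p_\Gamma(\varphi_kz_k)\ge\ep/2$ for all $k$. But $\sum\varphi_kz_k$ is WUC by Lemma~\ref{lem:glue}. This contradiction proves the claim.

\textbf{Step 3. Conclusion.}
By the claim and homogeneity, \eqref{eq:control} holds for $\ep=2^{-n}$ with some measure $\lambda_n$. Take $\lambda=\sum_n2^{-n}\lambda_n/(1+\lambda_n(K))$.
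\end{proof}

As a consequence, a V*-set can be tested against series which are WUC only infinitesimally and almost everywhere.

\begin{corollary}\label{cor:ae}
Let $\lambda$ be a control measure for a V*-set $\Gamma\subset\F(K)$. Suppose that $\sup_k\Lip(z_k)<\infty$, that $\|z_k\|_\infty\to0$, and that
\[
\sup_k\Lip_a(z_1,\dots,z_k)(x)<\infty\qquad\text{for $\lambda$-almost every }x.
\]
Then $p_\Gamma(z_k)\to0$.
\end{corollary}

\begin{proof}
We may assume that $\Lip(z_k)\le1$. The hypotheses pass to subsequences, so it suffices to prove that $\liminf p_\Gamma(z_k)\le3\ep$ for every $\ep>0$.

Choose $L$ and a compact set $F$, with $2C_\ep\lambda(K\setminus F)\le\ep$, on which the displayed supremum is less than $L$. Using Remark~\ref{rem:glue}, select inductively functions $\varphi_k$ equal to $1$ near $F$ and a subsequence, still denoted $(z_k)$, to which Lemma~\ref{lem:glue} applies. Then $p_\Gamma(\varphi_kz_k)\to0$. The function $(1-\varphi_k)z_k$ is $2$-Lipschitz and vanishes near $F$. By \eqref{eq:control}, $p_\Gamma((1-\varphi_k)z_k)\le3\ep+C_\ep\|z_k\|_\infty$.
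\end{proof}

\section{Property (V*) beyond finite Nagata dimension}\label{s:metric}

\subsection{A sufficient condition}
Let $F$ be a compact metric space with a measure $\lambda$. For $L>0$ and $f\colon F\to\R$, put
\[
\mathcal E_L(f)=\inf\Big\{\limsup_j\int_F\Lip_ah_j\,d\lambda:\ \Lip(h_j)\le L,\ h_j\to f\text{ uniformly}\Big\}.
\]
This is a convex function of $f$ with values in $[0,\infty]$.

\begin{definition}
The pair $(F,\lambda)$ is \emph{tame} if there is $L\ge2$ such that every sequence of $1$-Lipschitz functions on $F$ has a convex block sequence $(g_k)$ with $\mathcal E_L(g_k-g_l)\to0$ as $k,l\to\infty$.
\end{definition}

Tameness is a bi-Lipschitz invariant. It is also stable under finite unions of pairwise disjoint compact sets. Indeed, by convexity the condition on $(g_k)$ passes to further convex block sequences, so the pieces can be treated one after another. As they lie at positive distance from each other, close enough $L$-Lipschitz approximations of a $2$-Lipschitz function on the pieces form a $\max\{L,3\}$-Lipschitz function on the union.

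We will use the following theorem of Di Marino, Gigli and Pratelli \cite[Theorem~1.1]{DGP}. If $h$ is an $L$-Lipschitz real function on a subset $F$ of a metric space and $L'>L$, then $h$ has an $L'$-Lipschitz extension $\tilde h$ with $\Lip_a\tilde h=\Lip_ah$ on $F$.

\begin{proposition}\label{prop:tame}
Let $K$ be a compact metric space. Suppose that for every measure $\lambda$ on $K$ and every $\eta>0$ there is a compact $F\subset K$ such that $\lambda(K\setminus F)<\eta$ and $(F,\lambda|_F)$ is tame. Then $\F(K)$ has property \emph{(V*)}.
\end{proposition}

\begin{proof}
Suppose that $\Gamma$ is a V*-set which is not relatively weakly compact. Take $\xi$ and $(f_k)$ from Lemma~\ref{lem:james}, and let $\lambda$ be a control measure. For Lipschitz $\psi\colon K\to[0,1]$ and every $\ep>0$, inequality \eqref{eq:control} gives
\begin{equation}\label{eq:weighted}
p_\Gamma(\psi w)\le\ep\Lip(w)+C_\ep\int\psi\Lip_aw\,d\lambda+C_{\ep,\psi}\|w\|_\infty.
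\end{equation}
Fix $0<\ep<\xi/5$. Choose a compact set $F$, tame with some constant $L$, such that $2C_\ep\lambda(K\setminus F)\le\ep$. There is a convex block sequence $(g_k)$ of $(f_k)$ such that the $2$-Lipschitz functions $z_k=g_{k+1}-g_k$ satisfy
\[
\|z_k\|_\infty\to0,\qquad\mathcal E_L(z_k|_F)\to0,\qquad p_\Gamma(z_k)\ge\xi.
\]
Put $\ep'=\ep/(2L)$. Choose a Lipschitz $\varphi\colon K\to[0,1]$, equal to $1$ on $F$, with $2LC_{\ep'}\int_{K\setminus F}\varphi\,d\lambda\le\ep$. By \eqref{eq:weighted}, $\limsup_kp_\Gamma((1-\varphi)z_k)\le3\ep$.

Now fix $k$, and let $h_j$ be $L$-Lipschitz functions on $F$ with $|h_j-z_k|<\tau_j$ on $F$, where $\tau_j\to0$. Take $2L$-Lipschitz extensions $\tilde h_j$ as above, and set
\[
w_j=\max\{z_k-\tau_j,\min\{\tilde h_j,z_k+\tau_j\}\}.
\]
These functions are $2L$-Lipschitz, converge uniformly to $z_k$ on $K$, and agree with $\tilde h_j$ near $F$. Apply \eqref{eq:weighted} with $\ep'$ to $\varphi w_j$, use the lower semicontinuity of $p_\Gamma$, and take the infimum over $(h_j)$. This yields
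\[
p_\Gamma(\varphi z_k)\le2\ep+C_{\ep'}\mathcal E_L(z_k|_F)+C_{\ep',\varphi}\|z_k\|_\infty.
\]
Hence $\xi\le\limsup p_\Gamma(z_k)\le5\ep$, a contradiction.
\end{proof}

\subsection{Tame spaces}

\begin{proposition}\label{prop:examples}
If a compact metric space $F$ satisfies one of the conditions (i)--(iv) of Theorem~\ref{A}, then $(F,\lambda)$ is tame for every measure $\lambda$.
\end{proposition}

\begin{proof}
We repeatedly use that, by Mazur's theorem, a bounded sequence in a reflexive space has a norm convergent convex block sequence.

\emph{Case (i).} The argument resembles the proof of reflexivity of Sobolev spaces in \cite{ACD}. By hypothesis there are $n,c$ such that, for each $s>0$, the space $F$ has a cover $(B_i)$ by nonempty sets of diameter at most $cs$, with every set of diameter less than $s$ meeting at most $n+1$ of them. The cover is finite by compactness. Below, $C$ denotes constants depending only on $n$, $c$ and $\lambda(F)$.

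Pick $x_i\in B_i$. Put $\psi_i=(s/4-d(\cdot,B_i))^+$ and $\varphi_i=\psi_i/\sum_l\psi_l$, so that $\Lip(\varphi_i)\le C/s$. The set $I(x)=\{i:d(x,B_i)\le s/3\}$ has at most $n+1$ elements. Define
\[
P_sf=\sum_if(x_i)\varphi_i,\qquad Q_sf(x)=\frac1s\Big(\sum_{i\in I(x)}|f(x_i)-f(x)|^2\Big)^{1/2}.
\]
Then $\|P_sf-f\|_\infty\le Cs\Lip(f)$ and $Q_sf\le C\Lip(f)$. On $B(x,s/12)$ we have $P_sf=f(x)+\sum_{i\in I(x)}(f(x_i)-f(x))\varphi_i$, so $P_sf$ is $CQ_sf(x)$-Lipschitz there. It follows that $\Lip_aP_sf\le CQ_sf$. Using the uniform estimate for distant pairs of points, we also get $\Lip(P_sf)\le C\Lip(f)$.

Let $q(f)$ be the limit of $\|Q_{1/j}f\|_{L_2(\lambda)}$ along a free ultrafilter. This is a Hilbertian seminorm with $q(f)\le C\Lip(f)$. For a suitable $L$, we have $\mathcal E_L(f)\le Cq(f)$ for all $2$-Lipschitz $f$. Since every $q$-bounded sequence has a $q$-Cauchy convex block sequence, the pair is tame.

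\emph{Case (ii).} Here, and only here, we use the work of Bate, Eriksson-Bique and Soultanis \cite[Section~1, Theorems~1.2 and~1.5]{BES}. They show that, up to a null set, $F$ splits into countably many Borel sets $U_i$ with the following structure. On $U_i$ there are a measurable family of norms $|\cdot|_x$ on some $\R^{n_i}$ and a linear differential $f\mapsto\mathrm df$, where $\mathrm df\colon U_i\to\R^{n_i}$ is measurable and $|\mathrm df(x)|_x\le\Lip(f)$ almost everywhere. Moreover, every Lipschitz $f$ is a uniform limit of functions $h_j$ with $\Lip(h_j)\le\Lip(f)$ and $\Lip_ah_j(x)\to|\mathrm df(x)|_x$ almost everywhere.

Thus $\mathcal E_2(f)\le\int|\mathrm df(x)|_x\,d\lambda$ for $2$-Lipschitz $f$. After subdividing, the norms $|\cdot|_x$ are uniformly equivalent to the Euclidean norm on each $U_i$. The square integrable fields then form an $\ell_2$-sum of spaces isomorphic to Hilbert spaces. This sum is reflexive, and tameness follows.

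\emph{Case (iii).} By \cite{AGPP}, every $1$-Lipschitz function on $F$ is a uniform limit of $2$-Lipschitz functions $h$ with $\Lip_ah=0$. So $\mathcal E_4$ vanishes on $2$-Lipschitz functions.

\emph{Case (iv).} We may assume that $F\subset Y^*$ with $Y$ reflexive, so that $L_2(\lambda;Y)$ is reflexive. Let $f_k$ be $1$-Lipschitz on $F$. By Lemma~\ref{lem:smooth} and Mazur's theorem, there are $1$-Lipschitz $f_{k,j}\in\mathcal C(Y)$ such that, as $j\to\infty$, $f_{k,j}\to f_k$ uniformly on $F$ and $\nabla f_{k,j}$ converges in $L_2(\lambda;Y)$ to some $V_k$. By \eqref{eq:grad},
\[
\mathcal E_2\Big(\sum c_kf_k\Big)\le\int\Big\|\sum c_kV_k\Big\|\,d\lambda
\]
for finite sums with $\sum|c_k|\le2$. It remains to take a convergent convex block sequence of $(V_k)$.
\end{proof}

\subsection{Assembling the argument}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $K\subset M$ be compact, let $\lambda$ be a measure on $K$, and let $\eta>0$. By inner regularity, there are finitely many disjoint compact subsets of $K$, each contained in one of the given Borel sets, whose union $F$ satisfies $\lambda(K\setminus F)<\eta$. The pair $(F,\lambda|_F)$ is tame by Proposition~\ref{prop:examples} and stability under finite disjoint unions. Now apply Proposition~\ref{prop:tame} and Theorem~\ref{D}(a).
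\end{proof}

\section{Lipschitz-free spaces over dual Banach spaces}\label{s:dual}

We use two facts about a uniformly bounded sequence $(V_k)$ of measurable maps from a finite measure space into a separable Banach space $Y$.
\begin{enumerate}[(F1)]
\item If $Y$ does not contain $\ell_1$, then some convex block sequence of $(V_k)$ is weakly Cauchy at almost every point. This is a theorem of Talagrand \cite{Ta}.
\item If $V_k\to0$ weakly at almost every point, then some convex block sequence tends to $0$ in $L_1(\lambda;Y)$. Indeed, functionals on $L_1(\lambda;Y)$ are given by bounded weak$^*$ measurable maps into $Y^*$, so $(V_k)$ is weakly null and Mazur's theorem applies.
\end{enumerate}

Say that $(y_k)$ has \emph{weakly bounded variation} if $\sum(y_{k+1}-y_k)$ is WUC. This property survives summable perturbations. It also passes to convex block sequences, because blocking does not increase the total variation of a scalar sequence.

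The next lemma follows the selection method of Cembranos, Kalton, Saab and Saab \cite{CKSS}. What matters for us is that the coefficients of the blocks do not depend on the point, so that gradients remain gradients.

\begin{lemma}\label{lem:u}
Suppose that $Y$ has property \emph{(u)} and does not contain $\ell_1$. Let $\lambda$ be a measure on a compact metric space $K$, and let $V_k\colon K\to B_Y$ be continuous. Then some convex block sequence of $(V_k)$ has weakly bounded variation at $\lambda$-almost every point.
\end{lemma}

\begin{proof}
We may assume that $Y$ is separable and, by (F1), that $(V_k(x))$ is weakly Cauchy for almost every $x$. Let $\mathcal B$ be the set of all systems of rational coefficients defining a convex block sequence. It is a closed subset of a countable product of countable discrete spaces, hence Polish. For $b\in\mathcal B$, write $(V_k^b)$ for the corresponding blocks. The set
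\[
\Sigma=\{(x,b)\in K\times\mathcal B:(V_k^b(x))_k\text{ has weakly bounded variation}\}
\]
is an $F_\sigma$.

If $(V_k(x))$ is weakly Cauchy, then by (u) it is the sum of a sequence of weakly bounded variation and a weakly null sequence. By Mazur's theorem, some $b\in\mathcal B$ makes the latter absolutely summable, so $(x,b)\in\Sigma$. The Jankov--von Neumann theorem now gives a $\lambda$-measurable map $x\mapsto b(x)$ with $(x,b(x))\in\Sigma$ almost everywhere.

Put $W_k(x)=V_k^{b(x)}(x)$. Then $V_k-W_k\to0$ weakly almost everywhere. By (F2), there is a single $c\in\mathcal B$ with $\sum_k\int\|V_k^c-W_k^c\|\,d\lambda<\infty$. At almost every $x$, the sequence $(V_k^c(x))$ is thus a summable perturbation of $(W_k^c(x))$, which has weakly bounded variation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $\mathcal D$ be the set of $1$-Lipschitz members of $\mathcal C(Y)$ vanishing at $0$. By Lemma~\ref{lem:smooth}, their restrictions are uniformly dense in $B_{\Lip_0(K)}$ for every compact $K\ni0$.

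\emph{Proof of (a).} By Theorem~\ref{D}(a), it suffices to treat a compact set $K\subset Y^*$ containing $0$. Suppose that $\Gamma\subset\F(K)$ is a V*-set which is not relatively weakly compact, and let $\lambda$ be a control measure. Take $\xi$ and $(f_k)\subset\mathcal D$ from Lemma~\ref{lem:james}. Apply Lemma~\ref{lem:u} to $(\nabla f_k)$. We obtain a convex block sequence $(g_k)$ of $(f_k)$ such that, with $z_k=g_{k+1}-g_k$, the series $\sum\nabla z_k(x)$ is WUC for almost every $x$. By \eqref{eq:grad} and Corollary~\ref{cor:ae}, $p_\Gamma(z_k)\to0$. This contradicts $p_\Gamma(z_k)\ge\xi$. For $\ell_1$, take $Y=c_0$.

\emph{Proof of (b).} If $Y$ contains $\ell_1$, then $Y^*$ contains $L_1$ by the theorem of Pe\l czy\'nski and Hagler \cite{Ha}. We conclude by Theorem~\ref{C}(a), which is proved independently below.

Suppose now that $Y$ does not contain $\ell_1$ but $\F(Y^*)$ contains $c_0$. Containment of $c_0$ is compactly determined \cite{ANPP}, so some $\F(K)$, with $K\subset Y^*$ compact, contains a sequence $(\mu_n)$ equivalent to the basis of $c_0$. The set $\Gamma$ of finite sums $\sum a_n\mu_n$ with $|a_n|\le1$ is weakly precompact, so it has a control measure $\lambda$. Moreover $p_\Gamma(f)=\|Sf\|_{\ell_1}$, where $Sf=(\langle f,\mu_n\rangle)_n$.

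Since $\inf\|\mu_n\|>0$, the bounded set $S(\mathcal D)\subset\ell_1$ is not relatively compact. Hence there is a sequence $(f_k)\subset\mathcal D$, uniformly convergent on $K$, such that $(Sf_k)$ is equivalent to the basis of $\ell_1$. By (F1), it has a convex block sequence $(g_k)$ with $(\nabla g_k)$ weakly Cauchy almost everywhere. By (F2) and \eqref{eq:grad}, some convex block sequence $(w_k)$ of $(g_{2k}-g_{2k-1})$ satisfies $N_\lambda(w_k)\to0$. Then $\|Sw_k\|\to0$ by \eqref{eq:control}. This is impossible, because each $w_k$ has the form $\sum c_if_i$ with $\sum|c_i|=2$.
\end{proof}

\begin{corollary}
If $X$ has an unconditional basis, then $\F(X)$ has property \emph{(V*)} if and only if $X$ does not contain $c_0$. The free space over the trace class also has property \emph{(V*)}.
\end{corollary}

\begin{proof}
If $X$ does not contain $c_0$, then by James's theorem it is isomorphic to the dual of a space with a shrinking unconditional basis \cite{LT}. The converse holds because $X$ embeds into $\F(X)$. The space of compact operators on $\ell_2$ has a separable dual, and it has property (u) by \cite{GL}.
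\end{proof}

\begin{corollary}\label{cor:hered}
For a Banach space $Y$, the following are equivalent:
\begin{enumerate}[(i)]
\item $Y$ has property \emph{(u)} and does not contain $\ell_1$;
\item $\F(Z^*)$ has property \emph{(V*)} for every subspace $Z\subset Y$;
\item $\F(Z^*)$ is weakly sequentially complete for every subspace $Z\subset Y$.
\end{enumerate}
\end{corollary}

\begin{proof}
Only (iii)$\Rightarrow$(i) remains. By \cite{GK}, applied to separable subspaces, every $Z^*$ is weakly sequentially complete. This excludes $\ell_1$, and it implies (u) by Rosenthal's $c_0$-theorem \cite{Ro}.
\end{proof}

\section{Lipschitz-free spaces without property (V*)}\label{s:ex}

\subsection{Oscillating vector fields}
Let $X$ be a separable Banach space with a nondegenerate Gaussian measure $\gamma$. Every Lipschitz $f\colon X\to\R$ has a G\^ateaux derivative $f'$ at $\gamma$-almost every point. By \cite[Theorem~B]{CK}, the formula
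\[
\langle f,\partial v\rangle=\int\langle f'(x),v(x)\rangle\,d\gamma(x)
\]
defines a metric quotient map $\partial\colon L_1(\gamma;X)\to\F(X)$. In particular, $\|\partial\|\le1$ and $\Lip(f)=\operatorname{ess\,sup}\|f'\|$. The next lemma is a form of the familiar principle behind laminate constructions.

\begin{lemma}\label{lem:osc}
Let $0\ne x^*\in X^*$, let $v\in L_1(\gamma;\ker x^*)$, and let $\psi\colon\R\to\R$ be a bounded periodic Borel function with mean zero. Then $\|\partial(\psi(Rx^*)v)\|\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The Cameron--Martin space $H$ is a dense subspace of $X$, so $H\cap\ker x^*$ is dense in $\ker x^*$. By linearity and density, we may assume that $v=\rho h$, where $h\in H\cap\ker x^*$ and $\rho$ is Lipschitz with bounded support.

Gaussian integration by parts (see \cite[Section~2]{CK}) provides $\hat h\in L_1(\gamma)$ such that
\[
\int u\,\langle f',h\rangle\,d\gamma=\int f\,(\hat hu-\langle u',h\rangle)\,d\gamma
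\]
for Lipschitz $f$ and boundedly supported Lipschitz $u$. Take $u=\psi(Rx^*)\rho$. Since $x^*(h)=0$, we get
\[
\partial(\psi(Rx^*)v)=\int\psi(Rx^*(x))\,\Phi(x)\,d\gamma(x),\qquad\Phi=(\hat h\rho-\langle\rho',h\rangle)\,\delta\in L_1(\gamma;\F(X)).
\]
This holds first for Lipschitz $\psi$, and then in general by bounded convergence. The law of $x^*$ is absolutely continuous, so $\psi(Rx^*)\to0$ weak$^*$ in $L_\infty(\gamma)$ by the Riemann--Lebesgue lemma. Approximating $\Phi$ by simple functions finishes the proof.
\end{proof}

From now on $\Lambda(t)=\dist(t,2\Z)$, and $\theta\colon\R\to\{-1,1\}$ is the right derivative of $\Lambda$.

\subsection{A copy of $c_0$ in $\F(L_1)$}
The construction uses Riesz products. They play a comparable role in the treatment of Ornstein's non-inequalities in \cite{KW}.

\begin{proof}[Proof of Theorem~\ref{C}(a)]
Let $X=L_1(\{-1,1\}^\N)$. We regard the coordinates $r_n$ as elements of both $X$ and $X^*$. Put $\theta_n(x)=\theta(R_n\langle r_n,x\rangle)$, where $R_n>0$ is to be chosen. For finite $A\subset\N$, put $\theta_A=\prod_{n\in A}\theta_n$ and $r_A=\prod_{n\in A}r_n$. If $|A|\ge2$, then $\langle r_n,r_A\rangle=0$. So Lemma~\ref{lem:osc} lets us choose $R_1,R_2,\dots$ successively with
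\[
\sum_{\max A=n,\ |A|\ge2}\|\partial(\theta_Ar_A)\|\le2^{-n}\ep.
\]
Let $\mu_n=\partial(\theta_nr_n)$. For $a\in[-1,1]^N$ and every $x$, the function
\[
W_a(x)=\prod_{n\le N}(1+a_n\theta_n(x)r_n)
\]
is a probability density, so $\|\partial W_a\|\le1$. Expanding $\frac12\partial(W_a-W_{-a})$ gives $\|\sum a_n\mu_n\|\le1+\ep$.

On the other hand, $f_m(x)=R_m^{-1}\Lambda(R_m\langle r_m,x\rangle)$ is $1$-Lipschitz, and $f_m'=\theta_mr_m$ almost everywhere. Hence $(f_m)$ is biorthogonal to $(\mu_n)$. For all finitely supported $a$, we conclude that
\[
\max|a_n|\le\Big\|\sum a_n\mu_n\Big\|\le(1+\ep)\max|a_n|.\qedhere
\]
\end{proof}

\subsection{A separable dual lattice}

\begin{proof}[Proof of Theorem~\ref{C}(b)]
\textbf{Step 1. The space.}
Give $\Omega=\prod_{n\ge1}(\{1,\dots,4^n\}\times\{-1,1\})$ the uniform product probability, and denote its coordinates by $(j_n,r_n)$. Let $\mathcal S$ be the Schreier family, consisting of $\emptyset$ and the sets $A\subset\N$ with $|A|\le\min A$. It is compact in $2^\N$. Let $\E_A$ be the conditional expectation with respect to the coordinates in $A$. Define $Y$ as the completion of $C(\Omega)$ for the lattice norm
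\[
\|g\|=\sup_{A\in\mathcal S}\|g\|_A,\qquad\|g\|_A=\|\E_A(g^2)\|_\infty^{1/2},
\]
and put $X=Y^*$. Since $\|g\|_2\le\|g\|\le\|g\|_\infty$, the pairing $\langle g,w\rangle=\E(gw)$ maps $L_2(\Omega)$ continuously into $X$. Moreover,
\begin{equation}\label{eq:L1}
\|w\|_X\le\E|w|\quad\text{if $w$ depends only on the coordinates in some }A\in\mathcal S.
\end{equation}

The map $A\mapsto\|g\|_A$ is continuous when $g$ depends on finitely many coordinates, and hence for all $g\in Y$. So the supremum is attained. Each $\|\cdot\|_A$ is dominated by a multiple of $\|\cdot\|_2$. Therefore every $g\in Y$ attains its norm on the norm separable set $B_X\cap L_2(\Omega)$. A space with a separable James boundary has a separable dual \cite{Go}, so $X$ is separable. As a separable dual, the lattice $X$ does not contain $c_0$, and so it has property (V*) \cite{SS}.

\textbf{Step 2. A stopped walk.}
Let $\tau_n(t)\in\{1,\dots,4^n\}$ be congruent to $\lceil t\rceil$ modulo $4^n$. The parameters $R_1',R_1,R_2',R_2,\dots$ will be chosen large, in this order. For $x\in X$ put $g_0(x)=0$, and define
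\begin{align*}
I_n(x)&=\one_{\{j_n=\tau_n(R_n'\langle r_n,x\rangle)\}},&y_n(x)&=I_n(x)\,r_n\,\one_{\{|g_{n-1}(x)|<2\}},\\
\theta_n(x)&=\theta(R_n\langle y_n(x),x\rangle),&g_n(x)&=g_{n-1}(x)+\theta_n(x)y_n(x).
\end{align*}
Here $\theta_n(x)$ is a sign, while $I_n(x),y_n(x),g_n(x)$ are functions of the first $n$ coordinates of $\Omega$. We have $|g_n(x)|\le2$ and $y_n(x)\ne0$. As maps on $X$, all of them take finitely many values.

For $A=\{n_1<n_2<\cdots\}\in\mathcal S$, put $a_{n_i}=(-1)^{i-1}$ and
\[
w_n^A=\prod_{k\in A,\ k\le n}4^kI_k(1+a_k\theta_kr_k),\qquad q_n^A=\E\big(w_{n-1}^A\one_{\{|g_{n-1}|<2\}}\big).
\]
For fixed $x$, the function $w_n^A(x)$ is a probability density, so $\|w_n^A(x)\|_X\le1$ by \eqref{eq:L1}. Under this density the steps $\theta_kI_kr_k$, $k\le n$, are independent. The $k$-th step equals $a_k$ if $k\in A$. Otherwise it is symmetric with values in $\{0,\pm1\}$, and it is nonzero with probability $4^{-k}$. The sequence $(g_k)$ is the walk with these steps, stopped at $\pm2$. Consequently, $q_n^A$ does not depend on $x$, is nonincreasing in $n$, and lies in $[2/3,1]$.

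Define
\[
v_n=4^nI_nr_n/q_n^\emptyset,\qquad\mu_n=\partial(\theta_nv_n).
\]
At every $x$ we have $\|v_n\|_X\le3/2$ and $\langle y_n,v_n\rangle=1$. For $k\ne n$, integration in $r_{\max\{k,n\}}$ gives $\langle y_k,v_n\rangle=0$.

\textbf{Step 3. The sequence $(\mu_n)$ is weakly Cauchy.}
For $n\in A$,
\[
w_n^A-w_{n-1}^A-a_nq_n^A\theta_nv_n=w_{n-1}^A(4^nI_n-1)+a_n\theta_n\big(4^nw_{n-1}^AI_nr_n-q_n^Av_n\big).
\]
The first term on the right equals $\sum_j\psi_j(R_n'\langle r_n,x\rangle)\,w_{n-1}^A\one_{\{j_n=j\}}$, where $\psi_j=4^n\one_{\{\tau_n=j\}}-1$ has mean zero and $w_{n-1}^A\one_{\{j_n=j\}}\in\ker r_n$. In the second term, the bracket lies in $\ker y_n$ and does not depend on $R_n$.

Apply Lemma~\ref{lem:osc} to the first term, and then to the second term on each level set of $y_n$. Only the finitely many sets $A\cap[1,n]$ are involved. Thus, for $R_n'$ and then $R_n$ large enough, the image of the right-hand side under $\partial$ has norm at most $2^{-n}$ for all $A\ni n$. Summing over $n\in A$, we obtain
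\begin{equation}\label{eq:alt}
\Big\|\sum_{n\in A}a_nq_n^A\mu_n\Big\|\le3\qquad(A\in\mathcal S).
\end{equation}

If $(\mu_n)$ were not weakly Cauchy, there would be a $1$-Lipschitz $f$, a number $\eta>0$ and indices $n_1<n_2<\cdots$ with $\langle f,\mu_{n_{2i-1}}-\mu_{n_{2i}}\rangle\ge\eta$ for all $i$. For any $m$, some $A\in\mathcal S$ consists of $m$ of these pairs. By \eqref{eq:alt} and the monotonicity of $q_n^A$, we would get $\frac23m\eta-\frac12\le3$, which fails for large $m$.

\textbf{Step 4. The sequence $(\mu_n)$ does not converge weakly.}
The map $y_n$ is locally constant outside a locally finite union $Z_n$ of closed hyperplanes. This closed null set is determined before $R_n$. Put $\chi_0=1$ and $\chi_n=\min\{\chi_{n-1},L_n\dist(\cdot,Z_n)\}$, with $L_n$ so large that $\int\chi_n\,d\gamma>3/4$. We also require that $\Lip(\chi_n)/R_n\le2^{-n}/12$.

Each function $\chi_n\one_{\{y_n=y\}}$ is Lipschitz, because a segment joining different level sets of $y_n$ meets $Z_n$. Therefore
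\[
f_N(x)=\sum_{n\le N}R_n^{-1}\chi_n(x)\,\Lambda(R_n\langle y_n(x),x\rangle)
\]
is Lipschitz, and $\|f_N'-\sum_{n\le N}\chi_n\theta_ny_n\|\le1/12$ almost everywhere. As $(\chi_n)$ is nonincreasing, the last sum is a convex combination of $g_0,\dots,g_N$. Hence $\Lip(f_N)\le3$. Biorthogonality gives
\[
\langle f_N,\mu_n\rangle\ge5/8\quad(n\le N),\qquad\langle f_N,\mu_n\rangle\le1/8\quad(n>N).
\]
Let $f$ be a weak$^*$ cluster point of $(f_N-f_N(0))$. A weak limit $\mu$ of $(\mu_n)$ would satisfy both $\langle f,\mu\rangle\ge5/8$ and $\langle f,\mu\rangle\le1/8$. So there is no such limit.
\end{proof}

\subsection{Separating the three properties}

\begin{proof}[Proof of Theorem~\ref{D}(b)]
James's space $J$ is a separable dual which is not weakly sequentially complete. Hence $\F(J)$ does not contain $c_0$ by Theorem~\ref{B}(b), and it is not weakly sequentially complete by \cite{GK}. Weak sequential completeness is compactly determined \cite{ANPP}, so a suitable compact subset of $J$ serves as $K_2$.

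We turn to $K_1$. In $E=C(\{-1,1\}^\N)$, the coordinates $r_n$ span $\ell_1$ isometrically. Put $\pi(t)=\sum2^{-n}t_nr_n$ for $t\in[0,1]^\N$, and let $K$ be the range of $\pi$. Let $t^{n,i}$ denote $t$ with its $n$-th coordinate replaced by $i$, and define
\[
\mu_n=2^n\int_{[0,1]^\N}\big(\delta(\pi(t^{n,1}))-\delta(\pi(t^{n,0}))\big)\,dt\in B_{\F(K)}.
\]
Testing against linear functionals shows that $(\mu_n)$ is equivalent to the basis of $\ell_1$.

We claim that $\Gamma=\{\mu_n:n\in\N\}$ is a V*-set in $\F(E)$. Let $g_i$ be functions on $E$ all of whose finite sums $\sum\pm g_i$ are $1$-Lipschitz, and fix indices $n_1,\dots,n_N$. The vectors $r_{n_i}$ lie in a subspace $E_0\subset E$ isometric to some $\ell_\infty^m$. Convolve all the $g_i$ along $E_0$ with the same mollifier. This preserves the hypothesis and changes $\langle g_i,\mu_{n_i}\rangle$ arbitrarily little. We may thus assume that the $g_i$ are continuously differentiable along $E_0$.

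Define $\nu_i\in E_0^*=\ell_1^m$ by $\nu_i(u)=\int D_ug_i(\pi(t))\,dt$, where $D_u$ is the directional derivative. Then $\nu_i(r_{n_i})=\langle g_i,\mu_{n_i}\rangle$ and $\|\sum_{i\le N}\pm\nu_i\|\le1$. Since $\ell_1$ has cotype $2$ with constant $\sqrt2$, we get $\sum_{i\le N}\|\nu_i\|^2\le2$. It follows that $\sum_ip_\Gamma(g_i)^2\le2$, which proves the claim.

Let $K_1=K'\subset E$ be given by Proposition~\ref{prop:enlarge}. Then $\Gamma$ is a V*-set in $\F(K_1)$, so this space fails (V*). The quotient $\F(K_1)/\F(K)$ is the free space over the countable compact space obtained by collapsing $K$ to a point. It therefore has the Schur property \cite{AGPP}. Consequently, every weakly Cauchy sequence in $\F(K_1)$ is the sum of a norm convergent sequence and a weakly Cauchy sequence in $\F(K)$. The latter converges weakly by Theorem~\ref{B}(a), because $K$ embeds isometrically into $\ell_1$.
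\end{proof}

\begin{remark}
The space $K_1$ is the union of a compact subset of $\ell_1$ and a countable set. Thus, although $\F(\ell_1)$ has property (V*), subsets of $\ell_1$ cannot be added to the list in Theorem~\ref{A}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AGPP} R. J. Aliaga, C. Gartland, C. Petitjean and A. Proch\'azka, \emph{Purely 1-unrectifiable metric spaces and locally flat Lipschitz functions}, Trans. Amer. Math. Soc. 375 (2022), 3529--3567.

\bibitem{ANPP} R. J. Aliaga, C. No\^us, C. Petitjean and A. Proch\'azka, \emph{Compact reduction in Lipschitz-free spaces}, Studia Math. 260 (2021), 341--359.

\bibitem{APQ} R. J. Aliaga, E. Perneck\'a and A. Quero, \emph{Pe\l czy\'nski's property (V*) in Lipschitz-free spaces}, arXiv:2411.15107.

\bibitem{ACD} L. Ambrosio, M. Colombo and S. Di Marino, \emph{Sobolev spaces in metric measure spaces: reflexivity and lower semicontinuity of slope}, Adv. Stud. Pure Math. 67 (2015), 1--58.

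\bibitem{BES} D. Bate, S. Eriksson-Bique and E. Soultanis, \emph{Fragment-wise differentiable structures}, arXiv:2402.11284.

\bibitem{Bo} J. Bourgain, \emph{On weak completeness of the dual of spaces of analytic and smooth functions}, Bull. Soc. Math. Belg. S\'er. B 35 (1983), 111--118.

\bibitem{BGLMPS} B. M. Braga, C. Gartland, G. Lancien, P. Motakis, E. Perneck\'a and T. Schlumprecht, \emph{On the $L$-embeddability of Lipschitz-free spaces in their biduals}, arXiv:2610.08616.

\bibitem{CKSS} P. Cembranos, N. J. Kalton, E. Saab and P. Saab, \emph{Pe\l czy\'nski's property (V) on $C(\Omega,E)$ spaces}, Math. Ann. 271 (1985), 91--97.

\bibitem{CDW} M. C\'uth, M. Doucha and P. Wojtaszczyk, \emph{On the structure of Lipschitz-free spaces}, Proc. Amer. Math. Soc. 144 (2016), 3833--3846.

\bibitem{CK} M. C\'uth and O. F. K. Kalenda, \emph{Lipschitz-free spaces over separable Banach spaces and their complementability in the bidual}, arXiv:2610.21818.

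\bibitem{DGP} S. Di Marino, N. Gigli and A. Pratelli, \emph{Global Lipschitz extension preserving local constants}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 31 (2020), 757--765.

\bibitem{Go} G. Godefroy, \emph{Boundaries of a convex set and interpolation sets}, Math. Ann. 277 (1987), 173--184.

\bibitem{GK} G. Godefroy and N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003), 121--141.

\bibitem{GL} G. Godefroy and D. Li, \emph{Banach spaces which are $M$-ideals in their bidual have property (u)}, Ann. Inst. Fourier 39 (1989), 361--371.

\bibitem{Gr} A. Grothendieck, \emph{Crit\`eres de compacit\'e dans les espaces fonctionnels g\'en\'eraux}, Amer. J. Math. 74 (1952), 168--186.

\bibitem{Ha} J. Hagler, \emph{Some more Banach spaces which contain $\ell^1$}, Studia Math. 46 (1973), 35--42.

\bibitem{JPPQ} M. Jung, C. Petitjean, A. Proch\'azka and A. Quilis, \emph{Affine approximation in finite Nagata dimension and applications to Lipschitz-free spaces}, arXiv:2606.11723.

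\bibitem{KW} K. Kazaniecki and M. Wojciechowski, \emph{Ornstein's non-inequalities: Riesz product approach}, preprint, 2014.

\bibitem{KP} T. Kochanek and E. Perneck\'a, \emph{Lipschitz-free spaces over compact subsets of superreflexive spaces are weakly sequentially complete}, Bull. Lond. Math. Soc. 50 (2018), 680--696.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces I, II}, Springer, 1977 and 1979.

\bibitem{Ro} H. Rosenthal, \emph{A characterization of Banach spaces containing $c_0$}, J. Amer. Math. Soc. 7 (1994), 707--748.

\bibitem{SS} E. Saab and P. Saab, \emph{On Pe\l czy\'nski's properties (V) and (V*)}, Pacific J. Math. 125 (1986), 205--210.

\bibitem{Ta} M. Talagrand, \emph{Weak Cauchy sequences in $L^1(E)$}, Amer. J. Math. 106 (1984), 703--724.

\end{thebibliography}

\end{document}
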